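\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cp}{cp}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}

\begin{document}
\title{\bfseries Monochromatic cycle partitions and the independence number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1963, P\'osa proved that a graph with independence number $\alpha$ can be partitioned into at most $\alpha$ cycles. We study the multi-colour version of this theorem: how many vertex-disjoint monochromatic cycles are needed to cover a graph with independence number $\alpha$ whose edges are coloured with $r$ colours? S\'ark\"ozy (2011) showed that $25(\alpha r)^2\log(\alpha r)$ cycles are enough.

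We prove that $O(\alpha r\log r)$ cycles are enough, for all $\alpha\geq1$ and $r\geq 2$ and with no assumption on the number of vertices. We also show that this is optimal up to an absolute constant factor.

The main new tool concerns an arbitrary $r$-coloured bipartite graph with classes $S$ and $R$. We show that all but $O(r^7|S|)$ vertices of $R$ have a neighbourhood that can be covered by $r$ disjoint monochromatic cycles, however sparse the graph is.
\end{abstract}

\section{Introduction}

A \emph{monochromatic cycle partition} of an edge-coloured graph $G$ is a collection of vertex-disjoint cycles that together contain all vertices of $G$, and each of which has edges of only one colour. As usual in this subject, single vertices and single edges count as cycles. We want to know how small such a partition can be made when all we know about $G$ is the number of colours and the independence number.

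The question has two classical sources. One is the theorem of P\'osa \cite{Posa} that an uncoloured graph $G$ has a partition into at most $\alpha(G)$ cycles. The other is the study of coloured complete graphs, which began with Gerencs\'er and Gy\'arf\'as \cite{GG}. Bessy and Thomass\'e \cite{BT} proved that two cycles suffice for a $2$-coloured $K_n$. For $r$ colours, Erd\H os, Gy\'arf\'as, and Pyber \cite{EGP} proved that $O(r^2\log r)$ cycles suffice and conjectured that $r$ do. Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy, and Szemer\'edi \cite{GRSS} improved the bound to $100r\log r$ when $n$ is large in terms of $r$. Pokrovskiy \cite{Pok} disproved the conjecture for $r\geq3$, and recently Li and Wang \cite{LW} found colourings that require $(1-o(1))r\log\log r$ cycles, or even paths. Host graphs of large minimum degree are treated in \cite{DP,KLLP}, and the survey \cite{Gya} describes many other variants.

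Let $\cp(r,\alpha)$ be the least $k$ such that every $r$-coloured graph with independence number at most $\alpha$ has a monochromatic cycle partition of size at most $k$. S\'ark\"ozy \cite{Sar} introduced this parameter and proved that, for $r\geq2$,
\begin{equation}\label{eq:sar}
\alpha r\leq \cp(r,\alpha)\leq 25(\alpha r)^2\log(\alpha r).
\end{equation}
He conjectured that the lower bound is the truth, which fails by the examples just mentioned. For $r=2$, Balogh, Bar\'at, Gerbner, Gy\'arf\'as, and S\'ark\"ozy \cite{BBGGS} showed that $2\alpha$ disjoint cycles cover all but $o(n)$ vertices. To our knowledge, the upper bound in \eqref{eq:sar} is the best general one in the literature.

Our starting point is the work of Eugster and Mousset \cite{EM} on the same class of host graphs. They study the number $c_{r,s,\alpha}(n,\F_c)$ of monochromatic cycles needed to cover an $n$-vertex graph in this class if only $s$ of the $r$ colours may be used, and they find its order of growth in $n$ whenever $s<r$. For $s=r$ they rely on \eqref{eq:sar}. In that case there is no growth in $n$, and the problem is the dependence on $r$ and $\alpha$.

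\subsection{Our results}

We determine $\cp(r,\alpha)$ up to an absolute constant factor. The lower bound holds even for paths.

\begin{theorem}[Lower bound]\label{thm:lower}
There is an absolute constant $c>0$ such that for all $r\geq2$ and $\alpha\geq1$, there are arbitrarily large $r$-coloured graphs with independence number $\alpha$ that cannot be partitioned into fewer than $c\alpha r\log r$ monochromatic paths.
\end{theorem}

Our main result is the matching upper bound.

\begin{theorem}[Upper bound]\label{thm:upper}
There is an absolute constant $C$ such that for all $r\geq2$, every $r$-coloured graph $G$ can be partitioned into at most $C\alpha(G)\,r\log r$ monochromatic cycles.
\end{theorem}

\begin{corollary}
Uniformly for $r\geq2$ and $\alpha\geq1$, we have $\cp(r,\alpha)=\Theta(\alpha r\log r)$. In particular, $c_{r,r,\alpha}(n,\F_c)=O(\alpha r\log r)$ for every $n$.
\end{corollary}

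Thus the bound of \cite{GRSS} and the bound of P\'osa can be multiplied, and the result is sharp. Assuming that $G$ is large would not make Theorem~\ref{thm:upper} easier, since adding a large disjoint clique increases $\alpha(G)$ only by one. We therefore have to deal with sparse graphs, in which two vertices that we wish to put on the same cycle may be joined only by very long paths. The following theorem does this.

\begin{theorem}[Neighbourhoods]\label{thm:nbhd}
Let $H$ be an $r$-coloured bipartite graph with classes $S$ and $R$. Then for all but at most $10^{12}r^7|S|$ vertices $b\in R$, there are at most $r$ disjoint monochromatic cycles in $H$ that cover $N(b)$.
\end{theorem}

For complete bipartite $H$, this is a one-sided covering lemma of the kind used in \cite{EGP,GRSS}. The point is that $H$ need not be complete, or even dense. This allows us to cover the whole neighbourhood of an independent set $I$ with $O(|I|r\log r)$ cycles, and so to lower the independence number by $|I|$ at that cost.

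Several ingredients come from earlier work. The scheme of reserving absorbers, covering greedily, and absorbing what is left is that of Erd\H os, Gy\'arf\'as, and Pyber \cite{EGP}. Induction on the independence number was used by P\'osa \cite{Posa} and S\'ark\"ozy \cite{Sar}. Our absorbers are built from a template of Montgomery \cite{Mon}, and the deletion step in Claim~\ref{cl:alter} is modelled on the rounding method of Chekuri, Quanrud, and Torres \cite{CQT}. The proof of Theorem~\ref{thm:nbhd} uses Dirac's fan argument \cite{Dir} and the sprinkling argument of \cite{ACCFR}. Its way of testing connectivity by sampling vertices is inspired by Dinitz and Krauthgamer \cite{DK}, and its summation over all scales by Bencz\'ur and Karger \cite{BK}.

\subsection{Notation}

Logarithms are natural, $[k]=\{1,\dotsc,k\}$, and all implicit constants are absolute. Disjoint means vertex-disjoint. A \emph{$q$-random} subset contains each element independently with probability $q$.

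For a nonempty vertex set $X$ in a coloured graph $G$, we write $\ell(X)$ for the largest number of vertices of a monochromatic cycle in $G[X]$. By the Erd\H os--Gallai theorem \cite{EG}, every graph has a cycle with at least as many vertices as its average degree. So each colour has average degree at most $\ell(X)$ in $G[X]$.

\section{Proof of Theorem~\ref{thm:lower}}

By taking $\alpha$ disjoint copies and adjusting $c$, we may assume that $\alpha=1$ and that $r$ is large. Let $q$ be a large integer, and put $m=\lceil\log q\rceil$ and $s=mq^2$. We will colour a complete graph with $5mq^2$ colours so that more than $mq^2(\log q)/16$ paths are needed. The theorem follows by taking $q$ maximal with $5mq^2\leq r$.

\paragraph{The construction.}
A \emph{left label} is a tuple $(x,g_1,\dotsc,g_{2q})$, where $x\in[q]$ and each $g_i\colon[q]\to[2q]$ is injective. A \emph{right label} is a pair $(f,h)$, where $f\colon[q]\to[2q]$ is injective and $h\colon[q]\to[q]$ is arbitrary.

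The vertex set consists of parts $V_1,\dotsc,V_m$ of the same size $n$, which is large in terms of $q$. Each vertex of $V_a$ has a \emph{class} in $\mathbf Z_s$, a left label for each $a'>a$, and a right label for each $a'<a$. We choose $n$ so that within each part, all combinations of these data can occur equally often, and we assign them in this way.

An edge inside a part is coloured with the sum of the classes of its ends. This uses $s$ colours, and every path in one of these colours stays within two classes of one part.

Now let $u\in V_a$ and $v\in V_{a'}$, where $a<a'$. Let $(x,g_1,\dotsc,g_{2q})$ be the label of $u$ for $a'$, and let $(f,h)$ be the label of $v$ for $a$. Put
\[ i=f(x),\qquad j=h(x),\qquad z=g_i(j), \]
and give $uv$ the colour $(a+a'\bmod m,\,i,\,z)$. This uses $4mq^2$ new colours. The edges between $V_a$ and $V_{a'}$ with given $(x,i,j,z)$ form a complete bipartite graph, which we call a \emph{block}. Since $f$ and $g_i$ are injective, the colour of an edge and either one of its ends determine its block. So every path in one of the new colours lies in a single block.

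\paragraph{The analysis.}
Consider a partition into monochromatic paths. Each path meets at most two parts, so it suffices to show that every part is met by more than $q^2(\log q)/8$ paths. Suppose that $V_a$ is met by $t\leq q^2(\log q)/8$ paths. Call a block \emph{used} if it contains an edge of one of these paths, and let $t_{a'}$ be the number of used blocks between $V_a$ and $V_{a'}$.

\begin{claim}\label{cl:blocks}
The used blocks between $V_a$ and $V_{a'}$ can be divided into heavy and light ones, so that the heavy blocks contain at most $2t_{a'}n/q^3$ vertices of $V_{a'}$ in total, and a random vertex of $V_a$ lies in no light block with probability at least $\exp(-2t_{a'}/q^2)$.
\end{claim}

\begin{proof}
We use that $1-y\geq e^{-2y}$ for $0\leq y\leq1/2$.

Suppose first that $a<a'$. Let $\tau(x,i,j)$ be the number of used blocks of the form $(x,i,j,z)$, and call these blocks heavy if $\tau(x,i,j)>q/2$. There are at most $2t_{a'}/q$ such triples, and the blocks of one triple all contain the same $n/(2q^2)$ vertices of $V_{a'}$. Now fix $x$ and reveal the values $g_i(j)$ of a random left label one at a time. Each is uniform on at least $q$ possibilities, so it avoids the light blocks with conditional probability at least $\exp(-2\tau(x,i,j)/q)$. We multiply over $i,j$ and average over $x$ using Jensen's inequality.

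Suppose next that $a>a'$. Let $\tau(x)$ be the number of used blocks with first entry $x$, and call these blocks heavy if $\tau(x)>q^2/2$. There are at most $2t_{a'}/q^2$ such values of $x$, each accounting for at most $n/q$ vertices of $V_{a'}$. Reveal the pairs $(f(x),h(x))$ of a random right label one at a time. Each is uniform on at least $q^2$ possibilities, so it avoids the light blocks with conditional probability at least $\exp(-2\tau(x)/q^2)$. We multiply over $x$.
\end{proof}

Let $X$ be the set of vertices of $V_a$ that lie in no light block. The class and the labels of a random vertex are independent. Hence $|X|\geq n\exp(-2t/q^2)\geq nq^{-1/4}$, and $X$ is spread equally over the $s$ classes. The paths inside $V_a$ therefore cover at most $2t|X|/s\leq|X|/4$ vertices of $X$. A path in a heavy block has at most one more vertex in $V_a$ than outside it. As the paths are disjoint, those in heavy blocks cover at most $2tn/q^3+t<|X|/2$ vertices of $X$. The paths in light blocks miss $X$. So $X$ is not covered, and this contradiction proves Theorem~\ref{thm:lower}.

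\section{Proof of Theorem~\ref{thm:upper}}

In this section we assume Theorem~\ref{thm:nbhd}, which is proved in Section~\ref{sec:nbhd}. Fix $r\geq2$. The heart of the proof is the following statement.

\begin{claim}\label{cl:main}
There is an absolute constant $C$ such that for every nonempty $r$-coloured graph $G$, there are an integer $t\geq1$ and at most $Ctr\log r$ disjoint monochromatic cycles whose removal lowers the independence number by at least $t$.
\end{claim}

Theorem~\ref{thm:upper} follows by applying the claim repeatedly until no vertex is left, because the values of $t$ add up to at most $\alpha(G)$. Before proving the claim, we construct the absorbers.

\subsection{Absorbers}

We need two published results, due to Fox and Sudakov \cite{FS} and to Montgomery \cite{Mon}.

\begin{lemma}[\cite{FS}]\label{lem:fs}
Let $0<\eps\leq1$ and $\Delta\geq1$. A graph with $n\geq32\Delta\eps^{-\Delta}k$ vertices and at least $\eps\binom n2$ edges contains every bipartite graph with $k$ vertices and maximum degree at most $\Delta$.
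\end{lemma}

\begin{lemma}[\cite{Mon}]\label{lem:mon}
There is a positive integer $h_0$ such that for every $h\geq h_0$, there is a bipartite graph of maximum degree at most $40$, with classes $X$ and $Y\cup Z$, where $|X|=3h$ and $Y,Z$ are disjoint sets of size $2h$, with the following property. For every $Z'\subseteq Z$ of size $h$, there is a perfect matching between $X$ and $Y\cup Z'$.
\end{lemma}

\begin{definition}[Absorber]
An \emph{$a$-absorber} is a graph on $31a$ vertices together with a \emph{flexible set} of $6a$ of its vertices, such that deleting any $a$ flexible vertices leaves a graph with a Hamilton cycle.
\end{definition}

A graph with many edges and no long cycle must have a small dense subgraph, and so it contains an absorber.

\begin{lemma}\label{lem:abs}
There is an absolute constant $0<c_0<1$ such that the following holds. Let $a,k,\ell$ be positive integers with $h_0\leq a\leq c_0k(k/\ell)^{160}$. Then every graph with average degree at least $2k$ and no cycle on more than $\ell$ vertices contains an $a$-absorber.
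\end{lemma}

\begin{proof}
We first construct a bipartite $a$-absorber of maximum degree at most $80$. Take the graph of Lemma~\ref{lem:mon} with $h=5a$ and $X=\mathbf Z_{15a}$, and delete all but a set $F$ of $6a$ vertices of $Z$. Replace $X$ by new vertices $v_i$, $i\in\mathbf Z_{15a}$, and join $y\in Y\cup F$ to both $v_i$ and $v_{i+1}$ whenever $y$ was adjacent to $i$. After the deletion of any $a$ vertices of $F$, the perfect matching tells us which vertex to put between $v_i$ and $v_{i+1}$ in a Hamilton cycle.

Now consider the given graph, and note that $2k\leq\ell$. Pass to a connected subgraph of minimum degree greater than $k$, and take a depth-first search tree in it. Every edge joins a vertex to one of its $\ell-1$ nearest ancestors. Let $v$ be a lowest vertex with at least $k$ proper descendants. The subtree of each child of $v$ has at most $k$ vertices, so some of these subtrees have a union $Q$ with $k\leq|Q|<2k$. Every neighbour of $Q$ outside $Q$ is $v$ or one of its $\ell-2$ nearest ancestors. Thus $Q$ and its neighbours form a set of between $k$ and $3\ell$ vertices that spans at least $k^2/2$ edges. If $c_0$ is small enough, then Lemma~\ref{lem:fs} with $\eps=(k/3\ell)^2$ and $\Delta=80$ finds the absorber in this set.
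\end{proof}

An absorber has to lose exactly $a$ vertices. The next lemma makes up the number when the flexible set is dense. From now on, we fix $\delta=1/50$.

\begin{lemma}\label{lem:adjust}
Let $F$ be a set of $6a$ vertices in an $r$-coloured graph, and suppose that any $4a$ of them span more than $\delta a^2$ edges. Then for every $Q\subseteq F$ with $|Q|\leq a$, there are $O(r\log r)$ disjoint monochromatic cycles in $F\setminus Q$ that cover exactly $a-|Q|$ vertices.
\end{lemma}

\begin{proof}
We choose the cycles one at a time. Let $x$ be the number of vertices still to be covered. There are always $4a$ unused vertices in $F\setminus Q$, and some colour has density at least $\delta/(8r)$ on them. By averaging, some $x$ of them have at least this density in that colour, and so contain a monochromatic cycle on at least $\delta x/(16r)$ vertices. After $O(r\log r)$ such cycles, we have $x\leq\delta^2a/(1024r^2)$. If now $x\leq3$, then we finish with single vertices. Otherwise Lemma~\ref{lem:fs} with $\Delta=2$ gives a monochromatic cycle on exactly $2\lfloor x/2\rfloor$ unused vertices, and we add at most one single vertex.
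\end{proof}

\subsection{Proof of Claim~\ref{cl:main}}

\paragraph{Step 1: choosing where to work.}
Let $L=500\log r$, and choose a nonempty set $U\subseteq V(G)$ that maximizes $|U|^{1+1/L}/\ell(U)$. Write $u=|U|$ and $\ell=\ell(U)$. Then every nonempty $X\subseteq V(G)$ satisfies
\begin{equation}\label{eq:U}
\ell(X)\geq\ell\cdot(|X|/u)^{1+1/L}.
\end{equation}

Let $D(X)$ be one plus the average degree of $G[X]$, so that $D(X)\leq2r\ell(X)$. Choose a nonempty set $W\subseteq U$ that maximizes $|W|^2/D(W)$, and put
\[ D=D(W),\qquad\beta=|W|/D,\qquad K=2r\ell/D. \]
Then $K\geq1$, and $1\leq\beta\leq\alpha(G)$ by Tur\'an's theorem. Since $|W|^2/D\geq u^2/(2r\ell)$, we have
\begin{equation}\label{eq:W}
u\leq\sqrt K\,\beta D\qquad\text{and hence}\qquad u/\ell\leq2r\beta/\sqrt K.
\end{equation}

\begin{claim}\label{cl:greedy}
Let $x>0$ satisfy $u/x=O(r^8K^{161})$. Then every set $X\subseteq V(G)$ contains $O(\beta r\log r)$ disjoint monochromatic cycles that cover all but at most $x$ of its vertices.
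\end{claim}

\begin{proof}
Remove longest monochromatic cycles for as long as more than $x$ vertices remain. The function $\psi(y)=(u/y)^{1/L}$ is convex and decreasing, with $|\psi'(y)|=(u/y)^{1+1/L}/(Lu)$. Evaluate it at the number of remaining vertices. By \eqref{eq:U}, each step other than the last increases this value by at least $\ell/(Lu)$, and leaves it below $\psi(x)$. So there are at most $1+L(u/\ell)\psi(x)$ steps. Since $161/L<1/2$ and $r^{8/L}=O(1)$, we have $\psi(x)=O(\sqrt K)$, and the claim follows from \eqref{eq:W}.
\end{proof}

Let $c_1=c_0/(32\cdot16^{160})$ and
\[ a=\bigl\lfloor c_1D/(rK^{160})\bigr\rfloor. \]
If $a<h_0$, then $D=O(rK^{160})$, and so $u/\beta=O(rK^{161})$ by \eqref{eq:W}. We apply Claim~\ref{cl:greedy} to $V(G)$ with $x=\beta$ and cover the rest by single vertices. This partitions $G$ into $O(\alpha(G)r\log r)$ cycles, and Claim~\ref{cl:main} holds with $t=\alpha(G)$. So we assume from now on that $a\geq h_0$. In particular, $D\geq62ar$.

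\paragraph{Step 2: reserving absorbers.}
Put $k=\lfloor D/(16r)\rfloor$, so that $k\geq D/(32r)$ and $k/\ell\geq1/(16K)$. By the choice of $W$, every set $X\subseteq W$ with $|X|\geq|W|/2$ has $D(X)\geq D/4$. So some colour has average degree at least $2k$ in $G[X]$. As $X\subseteq U$, Lemma~\ref{lem:abs} gives a monochromatic $a$-absorber in $X$. Thus we can greedily find $N_0$ disjoint monochromatic $a$-absorbers in $W$, where
\[ N_0\geq|W|/(62a)\geq\beta. \]
In the flexible set $F_i$ of the $i$-th absorber, choose a set $B_i$ of $4a$ vertices that spans as few edges of $G$ as possible. Call the absorber \emph{sparse} if $B_i$ spans at most $\delta a^2$ edges, and \emph{dense} otherwise.

Let $c_2=\delta/(4\cdot62^2)$, and select $N=\lceil c_2\beta\rceil$ of the absorbers uniformly at random. Since $G[W]$ has fewer than $|W|D/2$ edges, the expected number of edges between different selected sets $B_i$ is at most
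\[ \frac{2N(N-1)}{N_0^2}\cdot\frac{|W|D}{2}\leq N\cdot c_2\beta\cdot\frac{62^2a^2D}{|W|}=\frac{\delta Na^2}{4}. \]
Fix a selection with at most this many such edges. Then at least half of the selected sets $B_i$ are incident with at most $\delta a^2$ of these edges. We keep the corresponding absorbers, which we call $A_1,\dotsc,A_m$, and we forget all the others. Note that $m=\Theta(\beta)$.

Let $\Gamma$ be obtained from $G[B_1\cup\dotsb\cup B_m]$ by deleting the edges inside $B_i$ for every dense $A_i$. Then for each $i\in[m]$,
\begin{equation}\label{eq:deg}
\sum_{v\in B_i}\deg_\Gamma(v)\leq3\delta a^2.
\end{equation}
Let $R_i$ consist of $a$ vertices of $B_i$ of smallest degree in $\Gamma$. By \eqref{eq:deg}, each of them has degree at most $\delta a$ in $\Gamma$. Let $R=R_1\cup\dotsb\cup R_m$, so that $|R|=ma$.

\paragraph{Step 3: covering greedily.}
Let $M=10^{12}r^7$ and $x=|R|/(8M)$. By \eqref{eq:W},
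\[ u/x=O\bigl(r^7\sqrt K\,D/a\bigr)=O(r^8K^{161}). \]
So by Claim~\ref{cl:greedy}, we can cover the vertices outside $A_1,\dotsc,A_m$ by $O(\beta r\log r)$ disjoint monochromatic cycles that avoid the absorbers, except for a set $S$ with $|S|\leq|R|/(8M)$.

\paragraph{Step 4: covering the neighbours of an independent set.}
We now choose vertices $b_1,\dotsc,b_{m'}\in R$ in $m'=\lceil m/8\rceil$ rounds. In each round, we also add some cycles to our collection. These consist of edges between $S$ and $R$, and each has at most as many vertices in $R$ as in $S$.

At the start of a round, let $S'$ and $R'$ be the uncovered parts of $S$ and $R$. Call a vertex $b\in R'$ \emph{eligible} if
\begin{enumerate}[(i)]
\item its neighbours in $S'$ can be covered by at most $r$ disjoint monochromatic cycles in the bipartite graph $G[S',R']$, and
\item it neither lies in the same set $R_i$ as an earlier choice nor is adjacent to one in $\Gamma$.
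\end{enumerate}
We have $|R\setminus R'|\leq|S|$. By Theorem~\ref{thm:nbhd}, at most $M|S|$ vertices of $R'$ violate (i). At most $(1+\delta)am/8$ violate (ii). So at least $|R|/2$ vertices are eligible. We choose one of them uniformly at random and add the cycles from (i), omitting any that miss $S'$.

At the end, $\{b_1,\dotsc,b_{m'}\}$ is an independent set in $G$, and all its neighbours in $S$ are covered. We will have to leave some vertices of the sparse absorbers uncovered, so we need to control its neighbours there as well.

\begin{claim}\label{cl:alter}
For some outcome, there is a set $I\subseteq\{b_1,\dotsc,b_{m'}\}$ with $|I|\geq m/16$ such that for every $i\in[m]$, at most $a$ vertices of $B_i$ are adjacent to $I$ in $\Gamma$.
\end{claim}

\begin{proof}
For $b\in R$, let $w_i(b)=|N_\Gamma(b)\cap B_i|/a$, and note that $w_i(b)\leq\delta$. By \eqref{eq:deg}, the expectation of $w_i(b_j)$ given the earlier rounds is at most $3\delta a/(|R|/2)=6\delta/m$.

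For $w\in\{\delta,\delta/2,\delta/4,\dotsc\}$, let $\Lambda_{i,w}$ be the sum of those values $w_i(b_j)$ that are at most $w$. Using $e^y\leq1+2y$ for $0\leq y\leq1$ in each of the $m'\leq m$ rounds, we get
\[ \EE\exp(\Lambda_{i,w}/w)\leq\exp(12\delta/w). \]
Whenever $\Lambda_{i,w}>1$, delete all $b_j$ with $w/2<w_i(b_j)\leq w$. Writing $\lambda=\Lambda_{i,w}/w$, the number of vertices deleted on account of $(i,w)$ is at most
\[ 2\lambda\cdot\mathbf 1[\lambda>1/w]\leq2e^{\lambda/2}\cdot e^{\lambda/2-1/(2w)}. \]
Its expectation is at most $2\exp((12\delta-1/2)/w)\leq2e^{-1/(4w)}$. The sum of these bounds over all $w$ is less than $1/16$. Hence there is an outcome in which at most $m/16$ vertices are deleted. Let $I$ consist of the others.

Fix $i$, and suppose that $w_i$ does not vanish on $I$. Choose $w$ such that the maximum of $w_i$ on $I$ lies in $(w/2,w]$. A vertex attaining this maximum was not deleted, so $\sum_{b\in I}w_i(b)\leq\Lambda_{i,w}\leq1$, as required.
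\end{proof}

\paragraph{Step 5: closing the absorbers.}
Fix an outcome and a set $I$ as in Claim~\ref{cl:alter}. Let $Q_i\subseteq R_i$ be the set of vertices of $A_i$ that were covered in Step~4, so that $|Q_i|\leq a$.

If $A_i$ is dense, then we use Lemma~\ref{lem:adjust} to cover exactly $a-|Q_i|$ further vertices of $F_i$ by $O(r\log r)$ cycles. If $A_i$ is sparse, then $\Gamma$ contains all edges of $G$ between $I$ and $B_i$. So at least $2a$ vertices of $B_i\setminus R_i$ have no neighbour in $I$, and we set aside $a-|Q_i|$ of them, to be left uncovered. In either case, exactly $a$ flexible vertices have been removed from $A_i$, and we cover the rest of $A_i$ by one monochromatic cycle.

In total we have used
\[ O(\beta r\log r)+m'r+m\cdot O(r\log r)=O(|I|\,r\log r) \]
disjoint monochromatic cycles. They cover $R$, and hence $I$. Every uncovered vertex lies in $S$ or was set aside, and in both cases it has no neighbour in $I$. Thus $I$ can be added to any independent set of uncovered vertices. This proves Claim~\ref{cl:main} with $t=|I|$.

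\section{Proof of Theorem~\ref{thm:nbhd}}\label{sec:nbhd}

For a colour $c\in[r]$, let $H_c$ be the spanning subgraph of $H$ formed by the edges of colour $c$, and let $N_c(b)$ be the neighbourhood of $b$ in $H_c$. We will show that for most $b$, each set $N_c(b)$ can be ordered so that every vertex is highly connected to most of its predecessors, even inside a sparse random set. We then insert the vertices into cycles one at a time, giving each colour its own random set.

Put
\[ p=\frac1{1000r^2}\qquad\text{and}\qquad\eta=\frac p{20r}. \]

\begin{definition}[Close vertices]
Let $j\geq1$. Two vertices $x,y\in S$ are \emph{$j$-close} in $H_c$ if, with probability at least $1/2$, an $(\eta/j)$-random subset of $S\cup R$ contains all interior vertices of some $x$--$y$ path in $H_c$.
\end{definition}

Call $b\in R$ \emph{bad for $c$} if there is a set $E\subseteq N_c(b)$ of some size $j\geq2$ in which every vertex fails to be $j$-close in $H_c$ to more than $(j-1)/10$ of the others. It is essential that the following bound loses nothing for the many possible values of $j$.

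\begin{claim}\label{cl:count}
For each colour $c$, at most $320\eta^{-2}|S|$ vertices are bad for $c$.
\end{claim}

\begin{proof}
Let $Y$ be the union of a $\sigma$-random subset of $S$ and an independent $\rho$-random subset of $R$. For $v\in S$, let $n_v$ be the number of vertices of $S$ in the component of $v$ in $H_c[Y\cup\{v\}]$, and put
\[ g(\sigma,\rho)=\sum_{v\in S}\EE[1/n_v]. \]
This is a polynomial. On $[0,1]^2$, it takes values in $[0,|S|]$ and is non-increasing in each variable. Since $n_v$ does not depend on whether $v\in Y$, the expected number of components of $H_c[Y]$ that meet $S$ is exactly $\sigma g(\sigma,\rho)$.

Call $b\in R$ \emph{pivotal} if it has neighbours in two different components of $H_c[Y\setminus\{b\}]$. Adding $b$ to $Y\setminus\{b\}$ never increases the number of components that meet $S$, and it decreases this number if $b$ is pivotal. Differentiating with respect to $\rho$, we obtain
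\[ -\sigma\,\frac{\partial g}{\partial\rho}\geq\sum_{b\in R}\PP[b\text{ is pivotal}]. \]
Let $\pi_b(q)$ be the probability that $b$ is pivotal when $\sigma=\rho=q$. As $\partial g/\partial\sigma\leq0$, integration along the diagonal gives
\begin{equation}\label{eq:pivot}
\sum_{b\in R}\int_0^1\frac{\pi_b(q)}q\,dq\leq g(0,0)-g(1,1)\leq|S|.
\end{equation}

Suppose that $b$ is bad for $c$, as shown by a set $E$ of size $j$. Then at least $j(j-1)/20\geq j^2/40$ pairs $\{x,y\}\subseteq E$ are not $j$-close. Let $\sigma=\rho=q\leq\eta/j$. For each such pair, consider the event that $Y\cap E=\{x,y\}$ and no $x$--$y$ path in $H_c$ has its interior in $Y\setminus E$. The two conditions are independent, and the second has probability at least $1/2$ by monotonicity. So the event has probability at least $q^2(1-q)^j/2\geq q^2/4$. These events are disjoint for different pairs, and each makes $b$ pivotal. Hence $\pi_b(q)\geq j^2q^2/160$, and $b$ contributes at least
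\[ \int_0^{\eta/j}\frac{j^2q}{160}\,dq=\frac{\eta^2}{320} \]
to the left side of \eqref{eq:pivot}.
\end{proof}

Since $320r\eta^{-2}\leq10^{12}r^7$, it remains to cover $N(b)$ for a fixed vertex $b$ that is not bad for any colour. By repeatedly choosing the last element, we can order each set $N_c(b)$ as $v_1^c,v_2^c,\dotsc$ so that for every $j$,
\begin{equation}\label{eq:order}
\text{$v_j^c$ is $j$-close in $H_c$ to all but at most $(j-1)/10$ of $v_1^c,\dotsc,v_{j-1}^c$.}
\end{equation}
We call $v_j^c$ a \emph{terminal} of \emph{colour} $c$ and \emph{index} $j$. Let $T_j$ be the set of all terminals of index at most $j$, so that $|T_j|\leq rj$.

\begin{claim}\label{cl:zones}
There are disjoint sets $Z_1,\dotsc,Z_r\subseteq S\cup R$, with union $Z$, such that
\begin{enumerate}[(i)]
\item $|T_j\cap Z|\leq j/10$ for every $j\geq1$, and
\item if $i<j$ and the terminals $v_i^c,v_j^c$ are $j$-close in $H_c$, then they are joined in $H_c$ by $4j$ internally disjoint paths with interiors in $Z_c$.
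\end{enumerate}
\end{claim}

\begin{proof}
Assign the vertices independently, putting each into $Z_c$ with probability $p$ for every $c$, and into none of the sets with probability $1-rp$.

With $k=\lfloor j/10\rfloor+1$, the probability that (i) fails for $j$ is at most $\binom{rj}k(rp)^k\leq(e/100)^k$. Each $k\geq1$ arises for at most ten values of $j$, so (i) fails with probability less than $0.3$.

For (ii), fix a $j$-close pair, and let $Z'$ be a $(1/2)$-random subset of $Z_c$. Then $Z'$ is $(p/2)$-random, and $p/2=10rj\cdot\eta/j$. So $Z'$ can be coupled to contain $10rj$ independent $(\eta/j)$-random sets. Therefore the probability that no path in $H_c$ between the pair has its interior in $Z'$ is at most $2^{-10rj}$. On the other hand, suppose that (ii) fails for the pair. The two terminals are non-adjacent, so by Menger's theorem, some set of fewer than $4j$ vertices of $Z_c$ meets the interiors of all such paths through $Z_c$. With conditional probability at least $2^{-4j}$, the set $Z'$ misses this set. Thus (ii) fails for the pair with probability at most $2^{(4-10r)j}$. Finally, $r\sum_{j\geq2}j\,2^{(4-10r)j}<0.1$.
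\end{proof}

The insertion step is a variant of Dirac's argument \cite{Dir}. A \emph{fan} from a vertex $v$ to a set is a collection of paths that start at $v$, are otherwise disjoint, and meet the set exactly in their other ends.

\begin{lemma}\label{lem:insert}
Let $C$ be a cycle on at least three vertices, let $P\subseteq V(C)$, and let $x,y$ be distinct vertices of $P$ that are consecutive among the vertices of $P$ on $C$. Suppose that $v\notin V(C)$ is joined to $x$ by $|P|+2$ internally disjoint paths, and likewise to $y$. Then the union of $C$ and these paths contains a cycle through $P\cup\{v\}$.
\end{lemma}

\begin{proof}
We work in this union. If there is a fan of $|P|+1$ paths from $v$ to $V(C)$, then two of them end on the same arc between consecutive vertices of $P$. We replace the part of this arc between their ends by the two paths.

Otherwise, by Menger's theorem, there is a set $X$ of at most $|P|$ vertices, not containing $v$, that meets every path from $v$ to $C$. Two of the given $v$--$x$ paths have no interior vertex in $X$, and hence no interior vertex on $C$. The same holds for two of the $v$--$y$ paths. The union of these four paths meets $C$ only in $x$ and $y$, and in this union, no single vertex other than $v$ meets every path from $v$ to $\{x,y\}$. So it contains a fan of two paths from $v$ to $\{x,y\}$, which we use to replace the arc between $x$ and $y$.
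\end{proof}

We now process the terminals in order of increasing index, breaking ties arbitrarily. We maintain disjoint, initially empty, cycles $C_c\subseteq H_c$ for $c\in[r]$ such that
\begin{enumerate}[(a)]
\item every processed terminal lies on one of the cycles, and
\item every vertex of $C_c$ is a processed terminal of colour $c$ or belongs to $Z_c$.
\end{enumerate}
Let $v=v_j^c$ be the next terminal. If $v$ already lies on one of the cycles, then we do nothing. Otherwise we change $C_c$ as follows, using only new vertices from $\{v\}\cup(Z_c\setminus T_j)$. By (b), these vertices lie on none of the other cycles.

By Claim~\ref{cl:zones}(i), no terminal of index at most $2$ lies in $Z$, so such a terminal is on no cycle before it is processed. For $j=1$, we let $C_c$ be the single vertex $v$. For $j=2$, the vertex $v$ is $2$-close to $v_1^c$ by \eqref{eq:order}, and we let $C_c$ consist of two of the paths from Claim~\ref{cl:zones}(ii).

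Suppose that $j\geq3$. Let $P$ be the set of processed terminals on $C_c$. Those of colours other than $c$ lie in $T_j\cap Z$, so
\[ |P|\leq j-1+j/10. \]
By (a) and (b), each of $v_1^c,\dotsc,v_{j-1}^c$ that is not in $Z$ belongs to $P$. By \eqref{eq:order}, the number of those that are also $j$-close to $v$ is at least
\[ \tfrac9{10}(j-1)-\tfrac j{10}>|P|/2. \]
Hence two of them, say $x$ and $y$, are consecutive among the vertices of $P$ on $C_c$. Claim~\ref{cl:zones}(ii) gives $4j$ paths from $v$ to $x$, and at most $j/10$ of them have an interior vertex in $T_j$. So at least $|P|+2$ of them have their interiors in $Z_c\setminus T_j$, and the same is true for $y$. Lemma~\ref{lem:insert} now gives a new cycle $C_c$ through $P\cup\{v\}$, and (a) and (b) still hold.

When all terminals have been processed, the cycles $C_1,\dotsc,C_r$ cover $N(b)$. This proves Theorem~\ref{thm:nbhd}, and with it Theorem~\ref{thm:upper}.

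\end{document}
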